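\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\title{On equivalence and singularity of laws\\ for the critical 2d stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a dichotomy for the critical two-dimensional stochastic heat flow observed at a fixed time in a bounded region. The laws obtained from any two admissible initial measures, at any two positive times, are mutually absolutely continuous if the coupling parameters agree, and they are mutually singular otherwise. We also prove the strong Feller property for such observations, with a H\"older bound in total variation. Singularity holds because the pair correlation of a single sample obeys the boundary condition of the planar Schr\"odinger operator with a point potential. Equivalence comes from a Girsanov coupling whose control acts through collisions between polymers.
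\end{abstract}

\section{Introduction}

The two-dimensional stochastic heat equation (SHE) with multiplicative noise is the formal equation
\begin{align}\label{SHE}
\frac{\partial}{\partial t}u_t(x)\,=\,\frac14\,\Delta u_t(x)\,+\,\sqrt{\mathsf v}\,\xi(t,x)\,u_t(x)\,,
\end{align}
where $\xi$ is a time-space white noise. One gives it a meaning by regularizing $\xi$ on a length scale $\varepsilon$ and letting the coupling $\mathsf v$ vanish at a finely tuned rate of order $1/\log\frac1\varepsilon$. Bertini and Cancrini~\cite{BC} found that the limiting second moment is governed by the Schr\"odinger operator $-\frac12\Delta^\lambda$ with a point potential at the origin. The parameter $\lambda>0$ records the tuning, and it enters through the boundary condition
\begin{align}\label{Origin}
\psi(x)\,=\,c_\psi\Big(\log|x|+\frac12\log\frac\lambda2+\gamma\Big)+o(1)\,,\qquad x\to0\,,
\end{align}
where $\gamma$ is the Euler--Mascheroni constant; see~\cite[Ch.~I.5]{AGHH}. After the study of higher moments in~\cite{CSZmom,GQT}, Caravenna, Sun, and Zygouras~\cite{CSZ} constructed the limit itself from lattice polymers. This is the \emph{critical 2d stochastic heat flow} (SHF), a process of random measures that Tsai~\cite{Tsai} later characterized axiomatically. Much is now known about its samples. They charge every disc~\cite{CT}, they are singular with respect to Lebesgue measure~\cite{CSZsing}, and they have a renormalized logarithm, the critical KPZ height field~\cite{KPZ}.

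Clark and Mian~\cite{CM} studied the planar diffusion that describes the separation of two polymers in this regime, as a step toward the continuum polymer measures of~\cite{CM2}. They constructed its local time $\mathbf L$ at the origin, which counts collisions between the two polymers. They also proved that the path measures for two parameters $\lambda$ and $\lambda'$ are equivalent, with a density proportional to $(\lambda'/\lambda)^{\mathbf L_T}$. It is natural to ask the same question about the flow: which of its laws are equivalent? In other words, what can be learned with certainty about the initial condition, the elapsed time, and $\lambda$ from one sample?

There is a well-developed theory for such questions below the critical dimension. In one dimension the logarithm of the SHE is locally absolutely continuous with respect to Brownian motion~\cite{CH}, and Hairer and Mattingly~\cite{HM} proved the strong Feller property for a large class of subcritical singular SPDEs. Neither approach applies to~\eqref{SHE}. No Gibbs description is available, and the argument of~\cite{HM} compensates for a change of initial condition by shifting the white noise that drives the solution. The SHF is not driven by a white noise. It is a black noise, and it becomes independent of $\xi$ in the limit~\cite{GT,CD}. The obstruction is already visible in the regularized equation, where producing a bounded potential $V$ by a shift of $\xi$ costs an entropy of order $\mathsf v^{-1}\iint V^2$, which diverges.

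In this article we answer the question for observations made at one time in a bounded region. The initial condition and the elapsed time have no effect on the null sets, whereas $\lambda$ is determined by a single sample (Theorem~\ref{ThmDichotomy}). Thus each $\lambda$ carries exactly one local measure class, which plays the part that the class of Wiener measure plays in one dimension. Moreover, the local law depends continuously in total variation on the initial condition (Theorem~\ref{ThmFeller}), and the condition~\eqref{Origin} holds for the pair correlation of almost every sample, not only for its mean (Theorem~\ref{ThmBoundary}). We know of no earlier absolute continuity or strong Feller theorem for the law of the SHF.

The idea behind the equivalence is as follows. To remove a difference $w$ between two solutions, we shift the noise by a multiple of $\sqrt{\mathsf v}\,w$. The entropy is then a multiple of $\mathsf v\iint w^2$. This is the quadratic variation of the mass of $w$, and it stays finite. The effect of the shift is to kill the paths that make up $w$ at a rate proportional to $\mathsf v\,u_t(x)$. That rate vanishes at typical points, but its integral along a polymer does not: heuristically, it is the local time $\mathbf L$ averaged over the second polymer. The main work is to show that this killing removes a definite fraction of \emph{any} positive measure in a short time, however irregular that measure is.

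Coupling by a change of measure, with a feedback that grows near the terminal time, is a known device; see Arnaudon, Thalmaier, and Wang~\cite{ATW}. Mueller~\cite{Mueller} coupled one-dimensional heat equations by studying the mass of their difference. Our Lemma~\ref{LemDetect} is related to the size-biasing arguments used for strong disorder, as in~\cite{BCT}. The new ingredients are the collision feedback and the inequality in Proposition~\ref{PropDeplete}.

\section{Formulation of the model and main results}

In Section~\ref{SubsecFlow} we fix a normalization of the flow and a class of initial data. The results are stated in Sections~\ref{SubsecDich} \&~\ref{SubsecBC}, and Section~\ref{SubsecOutline} describes the rest of the text.

\subsection{The flow and its initial data}\label{SubsecFlow}

Put $g_t(x):=\frac1{2\pi t}e^{-|x|^2/2t}$ and $G(t):=\lambda\nu'(\lambda t)$, where $\nu(a):=\int_0^\infty\frac{a^s}{\Gamma(s+1)}ds$ is the Volterra function. The function $G$ is positive and continuous on $(0,\infty)$, and $G(t)\sim (t\log^2\frac1t)^{-1}$ as $t\searrow0$. The operator $T_t:=e^{\frac t2\Delta^\lambda}$ has the symmetric kernel $g_t(x-y)+h_t^\lambda(x,y)$, where
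\begin{align}\label{Defh}
h_t^\lambda(x,y)\,:=\,2\pi\int_{0<r<s<t}g_r(x)\,G(s-r)\,g_{t-s}(y)\,ds\,dr\,;
\end{align}
see~\cite{CM}. Let $\mathscr Z^\vartheta_{s,t}(dx,dy)$ be the SHF of~\cite{CSZ} with $\vartheta=\log\lambda+\gamma$, and set $Z_{s,t}:=2\mathscr Z^\vartheta_{s,t}$. By~\cite[Thm.~1.2]{CSZ}, its law is invariant under translations of time and space, and
\begin{align}\label{Moments}
\E\big[Z_{0,t}(dx,dy)\big]&=g_{t/2}(y-x)\,dx\,dy\,,\nonumber\\
\Cov\big(Z_{0,t}(dx,dy),Z_{0,t}(dx',dy')\big)&=g_{t/4}\Big(\frac{y+y'-x-x'}2\Big)\,h_t^\lambda(x-x',y-y')\,dx\,dx'\,dy\,dy'\,.
\end{align}
For a finite signed measure $\mu$ on $\R^2$, define
$$\|\mu\|^2\,:=\,\int_0^1\|g_s*\mu\|_{L^2}^2\,ds\,.$$
This norm is equivalent to that of $H^{-1}(\R^2)$. For positive $\mu$ it is finite exactly when $\iint\log^+\frac1{|x-x'|}\,\mu(dx)\mu(dx')<\infty$.

\begin{definition}
Let $\mathcal M_0$ be the set of finite positive measures with $\|\mu\|<\infty$. A positive measure $\mu\ne0$ is \emph{admissible} if $\int e^{-|x|}\mu(dx)<\infty$ and its restriction to each disc $B_R:=\{|x|<R\}$ lies in $\mathcal M_0$. For $R\geq1$, let $\mathcal K_R$ be the set of $\mu\in\mathcal M_0$ carried by $B_R$ with $\|\mu\|\le R$ and $\mu(\R^2)\ge\frac1R$.
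\end{definition}

Lebesgue measure is admissible, and so is arc length on a line. For a bounded density $\phi$ we write $(Z_{s,t}\phi)(dy):=\int\phi(x)Z_{s,t}(dx,dy)$. The following routine extension is proved in Appendix~\ref{AppData}.

\begin{proposition}\label{PropData}
For $\mu\in\mathcal M_0$ and $s<t$, the measures $Z_{s,t}(g_\varepsilon*\mu)$ converge vaguely in probability as $\varepsilon\searrow0$. The limit $Z_{s,t}\mu$ is additive and positively homogeneous in $\mu$, and its mean and covariance are obtained by integrating the densities in~\eqref{Moments} against $\mu$. For admissible $\mu$, the increasing limit $Z_{s,t}\mu:=\lim_{R\to\infty}Z_{s,t}(1_{B_R}\mu)$ is locally finite.
\end{proposition}

\subsection{The dichotomy and the strong Feller property}\label{SubsecDich}

Throughout the article, $B\subset\R^2$ is an arbitrary fixed open disc. We write $Z_t\mu:=Z_{0,t}\mu$, and we let $\mathbf P^\lambda_{t,\mu}$ denote the law of the restriction of $Z_t\mu$ to $B$. It is a Borel probability measure on the space of Radon measures on $B$ with the vague topology.

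\begin{theorem}\label{ThmDichotomy}
Fix some $t,t',\lambda,\lambda'>0$ and admissible measures $\mu,\mu'$.
\begin{enumerate}[(i)]
\item If $\lambda=\lambda'$, then $\mathbf P^\lambda_{t,\mu}$ and $\mathbf P^{\lambda'}_{t',\mu'}$ are mutually absolutely continuous.
\item If $\lambda\ne\lambda'$, then $\mathbf P^\lambda_{t,\mu}$ and $\mathbf P^{\lambda'}_{t',\mu'}$ are mutually singular.
\end{enumerate}
\end{theorem}

\begin{remark}
The restriction to a bounded region cannot be dropped from (i). By~\eqref{Moments}, the average of $Z_t(c\,dx)$ over a large disc converges to $c$ in $L^2$. Hence the laws on the whole plane are singular for different values of $c$.
\end{remark}

\begin{remark}
By (i), every almost sure local property of the flow with flat data at time one holds for all admissible data at each positive time. Taking $\mu'=c\mu$ shows that $\mathbf P^\lambda_{t,\mu}$ is quasi-invariant under multiplication by constants. By (ii), the laws of the continuum polymer measures of~\cite{CM2} are mutually singular for different $\lambda$, since these measures determine the flow. This contrasts with the equivalence of the two-polymer path measures in~\cite{CM}.
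\end{remark}

The next theorem is the strong Feller property for local observations. Here $d_{\mathrm{TV}}$ denotes total variation distance.

\begin{theorem}\label{ThmFeller}
Fix some $t,\lambda>0$.
\begin{enumerate}[(i)]
\item For each $R\geq1$ there is a $C>0$ such that for all $\mu,\mu'\in\mathcal K_R$
$$d_{\mathrm{TV}}\big(\mathbf P^\lambda_{t,\mu},\mathbf P^\lambda_{t,\mu'}\big)\,\le\,C\,\|\mu-\mu'\|^{1/14}\,.$$
\item Let $\mu_k$ and $\mu$ be admissible. Suppose that $\|\chi(\mu_k-\mu)\|\to0$ for every $\chi\in C_c^\infty(\R^2)$, and that $\sup_k\int_{|x|>r}e^{-|x|}\mu_k(dx)\to0$ as $r\to\infty$. Then $d_{\mathrm{TV}}(\mathbf P^\lambda_{t,\mu_k},\mathbf P^\lambda_{t,\mu})\to0$.
\end{enumerate}
\end{theorem}

The exponent $\frac1{14}$ has not been optimized. We do not prove quasi-invariance under multiplication by a general smooth positive function, which would be a full Cameron--Martin theorem for the height field.

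\subsection{The boundary condition for a single sample}\label{SubsecBC}

Fix a nonnegative, nonzero $\varphi\in C_c^\infty(B)$. For a measure $\mathbf z$ and $\rho>0$, define
\begin{align}\label{DefC}
\mathcal C_\rho(\mathbf z)\,:=\,\int\varphi(y)\,(g_{\rho/2}*\mathbf z)(y)^2\,dy\,=\,\iint(g_{\rho/4}*\varphi)\Big(\frac{x+x'}2\Big)\,g_\rho(x-x')\,\mathbf z(dx)\,\mathbf z(dx')\,.
\end{align}
This is the pair correlation of $\mathbf z$ averaged over separations of order $\sqrt\rho$. Averaging the expression in parentheses in~\eqref{Origin} against $g_\rho$ gives $-\frac12a(\rho)$, where
$$a(\rho)\,:=\,\log\frac1{\lambda\rho}\,-\,\gamma\,.$$
The theorem below therefore says that~\eqref{Origin} holds sample by sample in this averaged sense.

\begin{theorem}\label{ThmBoundary}
Fix some $t,\lambda>0$ and an admissible $\mu$. For $\mathbf P^\lambda_{t,\mu}$ almost every $\mathbf z$, there is a number $\mathcal Q(\mathbf z)\in(0,\infty)$ such that
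\begin{align}\label{SampleBC}
\mathcal C_\rho(\mathbf z)\,=\,\mathcal Q(\mathbf z)\Big(\log\frac1{\lambda\rho}-\gamma\Big)\,+\,o(1)\qquad\text{as }\rho=2^{-k}\searrow0\,.
\end{align}
\end{theorem}

Time integrals of the leading term are familiar from the martingale descriptions of the SHF by Nakashima~\cite{Nakashima} and Chen~\cite{ChenYT}. Our interest is in the constant term at a fixed time, because it identifies $\lambda$.

\subsection{Outline of the remaining sections}\label{SubsecOutline}

\begin{itemize}
\item Section~\ref{SecLattice} introduces the lattice approximation and the moment estimates that we need.
\item Section~\ref{SecDeplete} proves the inequality on removal of mass and deduces a smoothing estimate from it.
\item Section~\ref{SecCoupling} constructs the coupling and proves (i) of Theorem~\ref{ThmDichotomy} and Theorem~\ref{ThmFeller}.
\item Section~\ref{SecBoundary} proves Theorem~\ref{ThmBoundary} and (ii) of Theorem~\ref{ThmDichotomy}.
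\item Section~\ref{SecLemmas} contains the proofs of three technical lemmas.
\end{itemize}
A diffusive rescaling maps the SHF to a multiple of the SHF with another value of $\lambda$~\cite[Thm.~1.2]{CSZ}. We therefore assume from now on that all terminal times are at most one. We write $f\preceq g$ when $f\le Cg$ for a constant that may depend on $\lambda$, $B$, $R$, and the fixed times and test functions. Statements about the lattice model are meant for all sufficiently large $N$. The threshold for $N$ may depend on the initial data and on the small parameters $\ell,\delta,\varepsilon$, but the constants implicit in $\preceq$ do not.

\section{The lattice approximation}\label{SecLattice}

\subsection{Lattice solutions}

Let $S$ be the simple random walk on $N^{-1/2}\Z^2$, let $q_k$ be the law of its $k$-step increment, and let $P$ denote convolution with $q_1$. Put $\Lambda_n:=N^{-1/2}\{z\in\Z^2:z_1+z_2\equiv n \bmod 2\}$. We use freely the local limit theorem, $q_k(x)=\frac2Ng_{k/2N}(x)+o(\frac1k)$ on $\Lambda_k$, and the Gaussian bound $q_k(x)\preceq\frac1Ng_{Ck/N}(x)$.

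Let $\omega(n,z)$, for $n\geq1$ and $z\in\Lambda_n$, be independent standard Gaussians, and let $\F_n$ be generated by those with time index \emph{less than} $n$. Define $\beta=\beta_N$, $\sigma$, and $e_n(z)$ by
$$\sigma^2\,:=\,e^{\beta^2}-1\,=\,\frac{1+\vartheta/\log N}{\sum_{k=1}^Nq_{2k}(0)}\,,\qquad e_n(z)\,:=\,e^{\beta\omega(n,z)-\beta^2/2}\,.$$
Thus $e_n(z)$ has mean one and variance $\sigma^2\sim\pi/\log N$. A \emph{solution} is a sequence of $\F_n$-measurable functions $v_n$ on $\Lambda_n$, defined from some time onward, such that
\begin{align}\label{Solution}
v_{n+1}\,=\,P(e_nv_n)\,.
\end{align}
We identify $v_n$ with the measure $\sum_zv_n(z)\delta_z$, so that $v_n(\R^2)$ is its total mass. We write $\langle u,v\rangle:=\sum_zu(z)v(z)$.

Set $n_s:=2\lfloor Ns/2\rfloor$, and let $\mu_N$ be the image of $\mu$ under rounding to the nearest point of $\Lambda_0$. The \emph{solution issued from $\mu$ at time $s$} is the one with $v_{n_s+1}=P\mu_N$. For densities in $C_c(\R^2)$ the next statement is~\cite[Thm.~1.1]{CSZ}, and the extension is in Appendix~\ref{AppData}.

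\begin{proposition}\label{PropConv}
If $v$ is issued from an admissible $\mu$ at a time $s<t$, then $v_{n_t}$ converges in law to $Z_{s,t}\mu$ in the vague topology. The convergence is joint for finitely many choices of $(\mu,s)$.
\end{proposition}

\subsection{Moment estimates}

Define $U_0(x):=1_{x=0}$ and, for $k\ge1$,
$$U_k(x)\,:=\,\sum_{r\ge1}\sigma^{2r}\sum_{\substack{k_1+\dots+k_r=k\\ k_i\geq 1}}\big(q_{k_1}^2*\dots*q_{k_r}^2\big)(x)\,.$$
Put $\bar U_k:=\sum_xU_k(x)$. Let $u$ and $v$ be solutions with deterministic initial data, with means $\bar u$ and $\bar v$, and let $m$ be the later of their starting times. Expanding~\eqref{Solution} in the centered variables $e_n(z)-1$ gives
\begin{align}\label{CovPoint}
\Cov\big(u_n(z),v_n(z')\big)=\sum_{m\le a\le b<n}\,\sum_{x,y}\bar u_a(x)\,\bar v_a(x)\,\sigma^2U_{b-a}(y-x)\,q_{n-b}(z-y)\,q_{n-b}(z'-y)\,.
\end{align}
Summing over $z,z'$, and using that the total mass is a martingale, we get
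\begin{align}\label{CovMass}
\Cov\big(u_n(\R^2),v_n(\R^2)\big)\,=\,\sum_{m\le a<n}\langle\bar u_a,\bar v_a\rangle\sum_{k<n-a}\sigma^2\bar U_k\,=\,\E\bigg[\sigma^2\sum_{m\le a<n}\langle u_a,v_a\rangle\bigg]\,.
\end{align}
We will use the following three known results.

\begin{enumerate}[(A)]
\item \emph{Renewal estimates}~\cite[Thm.~1.4]{CSZdick}. We have $\bar U_k\preceq\frac{\log N}NG(\frac kN)$ for $1\le k\le N$, and $\bar U_k\sim\frac{\log N}NG(\frac kN)$ uniformly for $\frac kN$ in a compact subset of $(0,1]$. Consequently, for $\ell\in(0,\frac12]$,
\begin{align}\label{Renewal}
\sum_{k\le N}\sigma^2\bar U_k\,\preceq\,1\qquad\text{and}\qquad\sum_{k\le\ell N/8}\sigma^2\bar U_k\,\succeq\,\log^{-2}\frac1\ell\,.
\end{align}

\item \emph{Third moments}~\cite[Thm.~1.4]{CSZmom}. Let $\mathcal Z_L^\beta(x)$ be the point-to-plane partition function of length $L$ from $x\in\Z^2$, which has mean one and uses the weights at times $1,\dots,L-1$. For $\phi\in C_c(\R^2)$, the third moment of $\frac1L\sum_x\phi(x/\sqrt L)\,\mathcal Z_L^{\beta_L}(x)$ is bounded as $L\to\infty$.

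\item \emph{Gaussian convexity}~\cite[Thm.~1]{ChenWK}. If $\log X$ is a convex Lipschitz function of a standard Gaussian vector, then $q\mapsto q^{-1}\log\E[X^q]$ is convex on $\R$. Comparing the values at $q=-1,1,2$ gives
\begin{align}\label{NegMom}
\E[X^{-1}]\,\le\,\E[X^2]\big/\E[X]^3\,.
\end{align}
This use of convexity for polymers appears in~\cite[Prop.~2.4]{CNZ}; see also~\cite{LX}.
\end{enumerate}

For an initial measure $\mu$ and a positive lattice measure $\zeta$, define
$$\|\mu\|_N^2\,:=\,\sum_{n=1}^N\langle P^n\mu_N,P^n\mu_N\rangle\,,\qquad\mathcal E(\zeta)\,:=\,\sum_{z,z'}\frac{\zeta(z)\,\zeta(z')}{|z-z'|+N^{-1/2}}\,.$$
The Gaussian bound on $q_k$ yields
\begin{align}\label{Green}
\mathcal G(x)\,:=\,\sum_{k=0}^Nq_{2k}(x)\,\preceq\,1+\log\Big(1+\frac1{|x|+N^{-1/2}}\Big)\,.
\end{align}
The proof of the next lemma is in Section~\ref{SubsecLemMom}.

\begin{lemma}\label{LemMom}
\begin{enumerate}[(i)]
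\item For $\mu,\mu'\in\mathcal M_0$ we have $\limsup_N\|\mu-\mu'\|_N\le2\|\mu-\mu'\|$.
\item Fix $R\geq 1$ and $\tau>0$. Let $v$ be issued from $\mu\in\mathcal K_R$ at time $0$, and let $\frac{\tau N}4\le n\le N$. For every square $Q\subset B_{R+2}$ of side $\delta\le\frac12$,
$$\E\big[\mathcal E(1_{B_{R+2}}v_n)\big]\,\preceq\,1\qquad\text{and}\qquad\E\big[v_n(Q)^{-1}\big]\,\preceq\,\delta^{-3}\,.$$
\end{enumerate}
\end{lemma}

Letting $N\to\infty$ in (ii) recovers the known fact that $(Z_t\mu)(\varphi)>0$ almost surely.

\section{Removing mass through collisions}\label{SecDeplete}

Given a small $\ell>0$, an \emph{$\ell$-block} is a set of times $I=\{m,\dots,m+2L-1\}$ with $L:=\lfloor\ell N/2\rfloor$. We write $m':=m+2L$. An \emph{$\ell$-cell} is a half-open square of the grid $\sqrt\ell\,\Z^2$. Put
$$p(\ell)\,:=\,\log^{-18}\frac1\ell\,.$$

\subsection{A bounded random variable that detects a polymer}

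For $y\in\Lambda_m$, let $X_y$ be the total mass at time $m'$ of the solution that equals $\delta_y$ at time $m$. Weighting the environment by $X_y$ amounts to planting a polymer that starts at $y$. The lemma below gives a bounded random variable that detects this polymer, and whose sensitivity to the noise is controlled by a second solution.

\begin{lemma}\label{LemDetect}
There is an $\ell_0=\ell_0(\lambda)>0$ such that the following holds for $\ell\le\ell_0$ and $N\ge N_0(\ell,\lambda)$. Let $I$ be an $\ell$-block, $Q$ an $\ell$-cell, and $\zeta$ a probability measure on $Q\cap\Lambda_m$ with $\mathcal E(\zeta)\le\ell^{-12}$. Let $\zeta_n$ be the solution with $\zeta_m=\zeta$. Then
\begin{align}\label{ZetaQV}
\E\bigg[\sigma^2\sum_{n\in I}\langle\zeta_n,\zeta_n\rangle\bigg]\,\preceq\,\log\frac1\ell\,,
\end{align}
and there is a $[0,1]$-valued function $\Psi$ of the noise in $I$ such that
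\begin{enumerate}[(i)]
\item $\Cov(X_y,\Psi)\ge p(\ell)$ for every $y\in Q\cap\Lambda_m$,
\item $\E\big[(e_n(z)-1)\Psi\,\big|\,\F_n\big]\le\frac12\wedge\sigma^2\zeta_n(z)$ for every $n\in I$ and $z\in\Lambda_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M:=\zeta_{m'}(\R^2)$, which has mean one. By~\eqref{CovMass}, the left side of~\eqref{ZetaQV} equals $\Var(M)$. Using~\eqref{Renewal}, \eqref{Green}, and Jensen's inequality, we obtain
$$\Var(M)\,\preceq\,\sum_{z,z'}\zeta(z)\,\zeta(z')\,\mathcal G(z-z')\,\preceq\,1+\log\big(1+\mathcal E(\zeta)\big)\,\preceq\,\log\frac1\ell\,.$$
We take $\Psi:=1\wedge\frac M\Gamma$ with $\Gamma:=C_0\log^{15}\frac1\ell$, where $C_0\geq1$ is chosen below.\vspace{.2cm}

\noindent Part (i): The variance of $X_y$ diverges with $N$, so we first replace $X_y$ by an averaged quantity. Define $\pi(x):=\frac1L1_{|x-y|\le\sqrt{L/N}}$ on $\Lambda_{m+L}$. Let $V$ be the total mass at time $m'$ of the solution that equals $P\pi$ at time $m+L+1$. The local limit theorem gives $q_L(x-y)\ge c\,\pi(x)$. Hence, if $\mathscr H$ is generated by the noise at times after $m+L$, then $\E[X_y|\mathscr H]-cV$ is an increasing function of $\omega$. The variables $X_y$ and $\Psi$ are also increasing. Applying Harris' inequality, first conditionally on $\mathscr H$ and then unconditionally, we find that
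\begin{align}\label{Harris}
\Cov(X_y,\Psi)\,\ge\,\Cov\big(\E[X_y|\mathscr H],\Psi\big)\,\ge\,c\,\Cov(V,\Psi)\,.
\end{align}

Next we claim that $\E[V^3]\preceq1$ uniformly in $\ell$. Since $\sum_{L<k\le N}q_{2k}(0)\to\frac1\pi\log\frac2\ell>0$, we have $\beta_N\le\beta_L$ for large $N$. A third moment is increasing in $\beta$, because it is an average over three walks of $e^{\beta^2\,\#\{\text{pair collisions}\}}$. The claim thus follows from (B) with any $\phi\geq 1_{\{|x|\le 1\}}$.

We now apply~\eqref{CovMass} to $V$ and $M$, keeping only the times $a$ with $L<a-m\le\frac32L$. For each of them, the inner product of the means is
$$\sum_{x,z}\pi(x)\,\zeta(z)\,q_{2(a-m)-L}(x-z)\,\succeq\,\frac1L\,.$$
Indeed, the index of $q$ lies between $L$ and $2L$, we have $|x-z|\le3\sqrt\ell$, and $\pi$ has mass of order one. By~\eqref{Renewal}, it follows that $\Cov(V,M)\succeq\log^{-2}\frac1\ell$. On the other hand, the inequalities of H\"older and Markov give
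$$\Cov\big(V,(M-\Gamma)^+\big)\,\le\,\E\big[VM1_{M>\Gamma}\big]\,\le\,\|V\|_{L^3}\|M\|_{L^2}\,\Gamma^{-1/6}\,\preceq\,C_0^{-1/6}\log^{-2}\frac1\ell\,.$$
Since $\Gamma\Psi=M-(M-\Gamma)^+$, a large enough $C_0$ gives $\Cov(V,\Psi)\succeq\log^{-17}\frac1\ell$. Together with~\eqref{Harris}, this proves (i) for small $\ell$.\vspace{.2cm}

\noindent Part (ii): Weighting by $e_n(z)$ has the same effect as adding $\beta$ to $\omega(n,z)$. This addition increases $M$, and it increases $\Psi$ by no more than it increases $M$. Therefore
$$\E\big[(e_n(z)-1)\Psi\,\big|\,\F_n\big]\,\le\,\E\big[(e_n(z)-1)M\,\big|\,\F_n\big]\,=\,\sigma^2\zeta_n(z)\,.$$
The left side is also at most $\E|e_n(z)-1|\le\sigma\le\frac12$.
\end{proof}

\subsection{An inequality for killed solutions}

A \emph{killing rate} is a family of $\F_n$-measurable variables $\kappa_n(z)\in[0,1]$. A \emph{killed solution} with this rate is a nonnegative adapted sequence satisfying
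\begin{align}\label{Killed}
w_{n+1}\,=\,P\big(e_n(1-\kappa_n)w_n\big)\,.
\end{align}
Once $\kappa$ is fixed, this equation is linear. We may therefore split $w$ at any time into parts and follow each part separately.

\begin{proposition}\label{PropDeplete}
In the setting of Lemma~\ref{LemDetect}, allow $\zeta$ to be $\F_m$-measurable. If $w$ is a killed solution and $w_m$ is carried by $Q$, then
\begin{align}\label{Deplete}
p(\ell)\,w_m(\R^2)\,\le\,\E\bigg[\sum_{n\in I}\langle\kappa_n,w_n\rangle\,+\,\sum_{n\in I}\Big\langle\tfrac12\wedge\sigma^2\zeta_n,\,(1-\kappa_n)w_n\Big\rangle\,\bigg|\,\F_m\bigg]\,.
\end{align}
\end{proposition}

\begin{proof}
All expectations in this proof are conditional on $\F_m$. Put $X:=\sum_yw_m(y)X_y$ and $D:=w_{m'}(\R^2)$, so that $0\le D\le X$. From~\eqref{Killed},
\begin{align}\label{MassBalance}
D-w_m(\R^2)\,=\,-\sum_{n\in I}\langle\kappa_n,w_n\rangle\,+\,\sum_{n\in I}\big\langle e_n-1,\,(1-\kappa_n)w_n\big\rangle\,.
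\end{align}
By (i) of Lemma~\ref{LemDetect},
$$p(\ell)\,w_m(\R^2)\,\le\,\Cov(X,\Psi)\,=\,\E\big[(X-D)\Psi\big]\,+\,\E\big[(D-w_m(\R^2))\Psi\big]\,.$$
The first term on the right is at most $\E[X-D]=\E\sum_{n\in I}\langle\kappa_n,w_n\rangle$. In the second term we insert~\eqref{MassBalance}, discard the negative sum, and apply (ii) of Lemma~\ref{LemDetect}.
\end{proof}

No regularity of $w_m$ is required in~\eqref{Deplete}. This is what allows us to iterate it over many blocks.

\subsection{Smoothing from $H^{-1}$ to total variation}

\begin{proposition}\label{PropSmooth}
Fix $R\geq 1$ and $s\in(0,1]$. Let $v,v'$ be issued at time $0$ from $\mu,\mu'\in\mathcal K_R$, and suppose that $d:=\|\mu-\mu'\|>0$ is sufficiently small. Then
$$\E\sum_z\big|v_{n_s}(z)-v'_{n_s}(z)\big|\,\preceq\,d\,\log^{10}\frac1d\,.$$
\end{proposition}

\begin{proof}
Put $W:=v-v'$, and define $w_1:=|W_1|$ and $w_{n+1}:=P(e_n|W_n|)$. Then $|W_n|\le w_n\le v_n+v_n'$. Hence $w$ is a killed solution for a rate satisfying $(1-\kappa_n)w_n=|W_n|$.

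Take $\ell:=\log^{-2}\frac1d$, and divide time into consecutive $\ell$-blocks. Let $b_i$ be the expected mass of $w$ at the start of the $i$th block. The expected mass killed during that block is $b_i-b_{i+1}$. At the start of the block, the expected mass outside $B_{1/\ell}$ is $O(e^{-1/\ell})$.

There are $O(\ell^{-3})$ cells that meet $B_{1/\ell}$. We apply~\eqref{Deplete} to the part of $w$ that starts in each of them, with $\zeta$ uniform on the lattice points of the cell. This is allowed since $\mathcal E(\zeta)\preceq\ell^{-1/2}$. For each cell, the expectation of the second sum in~\eqref{Deplete} is at most
$$\E\bigg[\sigma^2\sum_{n\in I}\langle\zeta_n,|W_n|\rangle\bigg]\,\le\,\E\bigg[\sigma^2\sum_{n\in I}\langle\zeta_n,\zeta_n\rangle\bigg]^{\frac12}\,\E\bigg[\sigma^2\sum_{n\le N}\langle W_n,W_n\rangle\bigg]^{\frac12}\,\preceq\,d\,\log^{\frac12}\frac1\ell\,.$$
Here we used~\eqref{ZetaQV} for the first factor, and~\eqref{CovMass}, \eqref{Renewal}, and (i) of Lemma~\ref{LemMom} for the second. Summing over the cells gives
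$$b_{i+1}\,\le\,\big(1-p(\ell)\big)\,b_i\,+\,C\big(e^{-1/\ell}+\ell^{-4}d\big)\,.$$
At least $\frac s{2\ell}$ blocks end before $n_s$, and the expected mass is nonincreasing. Thus
$$\E\big[w_{n_s}(\R^2)\big]\,\preceq\,e^{-sp(\ell)/2\ell}+p(\ell)^{-1}\big(e^{-1/\ell}+\ell^{-4}d\big)\,\preceq\,\ell^{-5}d\,.\qedhere$$
\end{proof}

\section{Coupling solutions through Girsanov transformations}\label{SecCoupling}

\subsection{A comparison between two ordered solutions}

A \emph{cylinder function} is a map $F(\mathbf z)=\Phi(\mathbf z(\psi_1),\dots,\mathbf z(\psi_k))$ with $\psi_i\in C_c(B)$ and $\Phi:\R^k\to[0,1]$ Lipschitz. Such an $F$ is Lipschitz with respect to the total variation norm on $B$. Cylinder functions generate the Borel $\sigma$-algebra. For any finite Borel measure on the space of Radon measures on $B$, every indicator function is an $L^1$ limit of cylinder functions.

\begin{proposition}\label{PropCouple}
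Fix $0<\tau\le t\le1$ and $R\geq 1$ with $B\subset B_R$, and put $m_*:=n_{t-\tau/2}$. Let $v$ be issued from a measure in $\mathcal K_R$ at a time $s\le t-\tau$. Let $u$ and $y$ be nonnegative solutions from time $m_*$ onward such that
$$u\,\ge\, v\qquad\text{and}\qquad\E\sum_ze^{-|z|}\,y_{m_*}(z)\,\le\,\mathfrak m\,,$$
where $\mathfrak m>0$ does not depend on $N$. Let $\Xi,\Xi'$ be the measures $u_{n_t}$ and $u_{n_t}+y_{n_t}$, taken in either order. There is a $\delta_*=\delta_*(\lambda,R,\tau)>0$ such that for all $\delta\in(0,\delta_*]$ and all cylinder functions $F$,
\begin{align}\label{Harnack}
\E\big[F(\Xi)\big]\,\le\,\E\big[F(\Xi')\big]\,+\,\big(e^{\delta^{-25}\mathfrak m^2}-1\big)^{\frac12}\,\E\big[F(\Xi')\big]^{\frac12}\,+\,\delta\,+\,o(1)\qquad\text{as }N\to\infty\,.
\end{align}
\end{proposition}

Taking $\delta=\mathfrak m^{2/27}$ when this is at most $\delta_*$, we get in particular
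\begin{align}\label{Additive}
\limsup_{N\to\infty}\,\big|\E[F(\Xi)]-\E[F(\Xi')]\big|\,\preceq\,\mathfrak m^{2/27}\,,
\end{align}
with a constant that does not depend on $F$.

The proof uses two elementary lemmas, which are proved in Sections~\ref{SubsecLemGir} \&~\ref{SubsecLemQV}. A \emph{shift} is a family of $\F_n$-measurable variables $\eta(n,z)$ that vanish outside a finite deterministic set. Its \emph{cost} is $\sum_{n,z}\eta(n,z)^2$.

\begin{lemma}\label{LemGir}
If the cost of a shift $\eta$ is surely at most $A$, then every measurable $[0,1]$-valued function $H$ satisfies
$$\E\big[H(\omega+\eta)\big]\,\le\,\E\big[H(\omega)\big]+(e^A-1)^{\frac12}\,\E\big[H(\omega)\big]^{\frac12}\,.$$
\end{lemma}

\begin{lemma}\label{LemQV}
Let $w$ be a killed solution and $D$ a bounded set. Put $\chi_n(z):=\mathrm P[S_{n_t}\in D\,|\,S_n=z]$. Then $Y_n:=\langle w_n,\chi_n\rangle$ is a nonnegative supermartingale, and for $m\le n_t$ and $r>0$,
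$$\Prob\bigg[\,\sigma^2\sum_{m\le n<n_t}\sum_z\big((1-\kappa_n)w_n\chi_n\big)(z)^2>r^2\,\bigg|\,\F_m\bigg]\,\le\,25\,\Big(\frac{Y_m}r\Big)^{\frac12}\,.$$
\end{lemma}

\subsection{Proof of Proposition~\ref{PropCouple}}

\begin{proof}
We kill $y$ near $B$ in stages that accumulate at the terminal time. The strength of the killing grows polynomially from one stage to the next, while the surviving mass decays faster than any power. Fix $\varepsilon>0$, and let $J$ be a large integer to be chosen at the end. For $j\ge0$ set
$$\delta_j:=2^{-j}\delta\,,\qquad m_j:=n_t-\lceil\delta_jN\rceil\,,\qquad\ell_j:=\delta_j^2\,,\qquad K_j:=\delta_j^{-8}\,.$$
Stage $j$ consists of the times $m_j\le n<m_{j+1}$. Let $D_j$ and $D_j'$ be the discs about the origin with radii $R+\delta_j^{1/4}$ and $R+\frac{11}{10}\delta_j^{1/4}$. Then $D_{j+1}\subset D'_{j+1}\subset D_j$, and both gaps are of order $\delta_j^{1/4}$. We take $\delta_*$ small enough that $m_0\geq m_*$, $\delta^2\le\ell_0(\lambda)$, and $D_0'\subset B_{R+1}$. It will be decreased further below.\vspace{.2cm}

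\noindent\emph{Step 1: the shifts.} For $n$ in a stage $j\le J$, define
$$\kappa_n(z)\,:=\,\Big(\tfrac12\wedge K_j\sigma^2v_n(z)\Big)\,1_{D_j}(z)\,,$$
and put $\kappa_n:=0$ at all other times. Let $w$ be the killed solution with $w_{m_*}=y_{m_*}$, so that $0\le w\le y$. The sequences $u^-:=u+w$ and $u^+:=u+y-w$ are both at least $v$, and they satisfy
$$u^\pm_{n+1}\,=\,P\big(e_n(u_n^\pm\pm\kappa_nw_n)\big)\,.$$
Define shifts $\eta^\pm$ by $e^{\beta\eta^\pm}:=1\pm\kappa w/u^\pm$, with $\eta^\pm:=0$ wherever $\kappa=0$. Then $u^\pm$ solves~\eqref{Solution} in the environment $\omega+\eta^\pm$. The shifts vanish before $m_*$, and at that time $u^-=u+y$ and $u^+=u$. Therefore, at time $n_t$,
\begin{align}\label{Exact}
(u+y)(\omega+\eta^-)\,=\,(u+w)(\omega)\qquad\text{and}\qquad u(\omega+\eta^+)\,=\,(u+y-w)(\omega)\,.
\end{align}
In stage $j$ we have $\kappa w/u^\pm\le K_j\sigma^2w$, and also $\kappa w/u^-\le\frac12$. Hence $\beta|\eta^\pm|\le2K_j\sigma^2w$. Since $\sigma^2\le2\beta^2$,
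\begin{align}\label{CostPoint}
\eta^\pm(n,z)^2\,\le\,8\,K_j^2\,\sigma^2\,w_n(z)^2\,1_{D_j}(z)\,.
\end{align}

\noindent\emph{Step 2: good blocks.} Divide stage $j$ into consecutive $\ell_j$-blocks and a remainder. The number of blocks lies between $\frac1{4\delta_j}$ and $\frac1{\delta_j}$. Call a block with first time $m$ \emph{good} if
$$\mathcal E(1_{B_{R+2}}v_m)\le K_j\qquad\text{and}\qquad v_m(Q)\ge K_j^{-1}\ \text{ for every $\ell_j$-cell $Q$ that meets $D_j$}\,.$$
This event lies in $\F_m$. There are $O(\delta_j^{-2})$ such cells. By (ii) of Lemma~\ref{LemMom} and Markov's inequality, stage $j$ contains a bad block with probability $O(\delta_j^{-1}\delta_j^{-2}\delta_j^{-3}K_j^{-1})=O(\delta_j^2)$. Let $\mathcal A_j\in\F_{m_j}$ be the event that all blocks before stage $j$ are good. Then $\Prob[\mathcal A_{J+1}^c]\preceq\delta^2$.

In a good block, the probability measure $\zeta:=1_Qv_m/v_m(Q)$ associated with such a cell satisfies
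\begin{align}\label{GoodZeta}
\mathcal E(\zeta)\le K_j^3=\ell_j^{-12}\qquad\text{and}\qquad\zeta_n\le K_jv_n\ \text{ for all }n\ge m\,.
\end{align}

\noindent\emph{Step 3: decay of the surviving mass.} Let $\chi^{(j)}$ and $Y^{(j)}$ be as in Lemma~\ref{LemQV} with $D=D_j'$. We claim that for some $c>0$ and all $0\le j\le J+1$,
\begin{align}\label{Decay}
\E\big[Y^{(j)}_{m_j}1_{\mathcal A_j}\big]\,\preceq\,\mathfrak m\,\epsilon_j\,,\qquad\text{where }\ \epsilon_0:=1\ \text{ and }\ \epsilon_j:=e^{-c\delta_j^{-1/2}}\ \text{ for }j\ge1\,.
\end{align}
The mean of $y$ evolves by $P$, so $\E\sum_ze^{-|z|}y_n(z)\preceq\mathfrak m$ for $m_*\le n\le n_t$. Azuma's inequality gives
\begin{align}\label{Azuma}
\mathrm P\Big[\max_{m_j\le n\le n_t}|S_n-S_{m_j}|\ge r\Big]\,\le\,4\,e^{-r^2/8\delta_j}\,.
\end{align}
Thus $\chi^{(0)}_{m_0}(z)\preceq e^{-|z|}$, which proves~\eqref{Decay} for $j=0$.

To prove it for $j+1$, let $\hat w$ be the killed solution that starts from $1_{D_j}w_{m_j}$ at time $m_j$ and whose rate $\hat\kappa$ equals $\kappa$ on $D_j$ and equals one off $D_j$. Then $\hat\kappa_n\ge\frac12\wedge K_j\sigma^2v_n$ everywhere during stage $j$. In a good block, apply Proposition~\ref{PropDeplete} to the part of $\hat w_m$ in each cell that meets $D_j$. By~\eqref{GoodZeta}, the second sum in~\eqref{Deplete} is at most the first. The mass in all other cells is killed at once. Hence, on the event that the block is good,
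$$\E\big[\hat w_{m'}(\R^2)\,\big|\,\F_m\big]\,\le\,\Big(1-\tfrac12p(\ell_j)\Big)\,\hat w_m(\R^2)\,.$$
Iterating over the blocks of stage $j$ gives, for small $\delta_*$,
\begin{align}\label{Confined}
\E\big[\hat w_{m_{j+1}}(\R^2)\,1_{\mathcal A_{j+1}}\big]\,\preceq\,\mathfrak m\,e^{-p(\ell_j)/8\delta_j}\,\le\,\mathfrak m\,e^{-\delta_j^{-1/2}}\,.
\end{align}

The difference $w_{m_{j+1}}-\hat w_{m_{j+1}}$ is at most the contribution to $y_{m_{j+1}}$ of the paths that are outside $D_j$ at some time in stage $j$. Suppose that such a path is at $z$ at time $m_j$ and in $D'_{j+1}$ at time $n_t$. Its maximal displacement is then at least a constant multiple of $\delta_j^{1/4}$, and also at least $|z|-R-1$. By~\eqref{Azuma}, this has probability $O(e^{-|z|}e^{-c\delta_j^{-1/2}})$. The weights from time $m_j$ onward have mean one and are independent of $y_{m_j}$. It follows that
$$\E\big\langle w_{m_{j+1}}-\hat w_{m_{j+1}},\,\chi^{(j+1)}_{m_{j+1}}\big\rangle\,\preceq\,\mathfrak m\,e^{-c\delta_j^{-1/2}}\,.$$
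Adding~\eqref{Confined} and decreasing $c$ proves~\eqref{Decay}.\vspace{.2cm}

\noindent\emph{Step 4: the cost.} By~\eqref{Azuma}, we have $\chi_n^{(j)}\ge\frac12$ on $D_j$ for $n\ge m_j$. Thus $w_n\le4(1-\kappa_n)w_n\chi_n^{(j)}$ on $D_j$. Apply Lemma~\ref{LemQV} at time $m_j$ with $r_j:=\mathfrak m\epsilon_j\delta_j^{-4}$. By~\eqref{CostPoint}, \eqref{Decay}, and Jensen's inequality,
$$\Prob\big[\,\mathcal A_j\text{ holds and the cost of stage $j$ exceeds }128K_j^2r_j^2\,\big]\,\preceq\,\Big(\frac{\mathfrak m\epsilon_j}{r_j}\Big)^{\frac12}\,=\,\delta_j^2\,.$$
Hence, outside an event of probability $O(\delta^2)$, the total cost of either shift is at most
$$128\,\mathfrak m^2\sum_{j\ge0}\delta_j^{-24}\epsilon_j^2\,\le\,\delta^{-25}\mathfrak m^2\,=:\,A\,,$$
provided that $\delta_*$ is small. This bound does not depend on $J$.\vspace{.2cm}

\noindent\emph{Step 5: conclusion.} Since $w_{n_t}(B)\le Y^{(J+1)}_{n_t}$, the supermartingale property and~\eqref{Decay} give $\E[w_{n_t}(B)1_{\mathcal A_{J+1}}]\preceq\mathfrak m\epsilon_{J+1}$. We choose $J$ so that $\mathfrak m\epsilon_{J+1}\le\varepsilon\delta^2$. With probability at least $1-O(\delta^2)\ge1-\delta$, the costs are then at most $A$ and $w_{n_t}(B)\le\varepsilon$.

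Take $\eta^-$ if $\Xi'=u_{n_t}+y_{n_t}$, and take $\eta^+$ otherwise. Let $\eta$ be obtained by setting this shift to zero from the first time at which its accumulated cost would exceed $A$. Then $\eta$ is again a shift, and its cost is surely at most $A$. By~\eqref{Exact}, with probability at least $1-\delta$ the measures $\Xi'(\omega+\eta)$ and $\Xi(\omega)$ differ by at most $\varepsilon$ in total variation on $B$. Therefore
$$\E\big[F(\Xi)\big]\,\le\,\E\big[F\big(\Xi'(\omega+\eta)\big)\big]+C_F\,\varepsilon+\delta\,.$$
We apply Lemma~\ref{LemGir}. Since $\varepsilon$ is arbitrary, \eqref{Harnack} follows.
\end{proof}

\subsection{Proofs of (i) of Theorem~\ref{ThmDichotomy} and Theorem~\ref{ThmFeller}}

\begin{proof}[Proof of (i) of Theorem~\ref{ThmDichotomy}]
Assume that $t'\le t$, and put $\tau:=t'$. Let $u$ be issued from $\mu$ at time $0$ and $y$ from $\mu'$ at time $t-t'$. By Proposition~\ref{PropConv}, the laws on $B$ of $u_{n_t}$, $y_{n_t}$, and $u_{n_t}+y_{n_t}$ converge to $\mathbf P^\lambda_{t,\mu}$, $\mathbf P^\lambda_{t',\mu'}$, and some law $\mathbf Q$, respectively.

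Restrict $\mu$ to a disc of positive mass. The restriction lies in $\mathcal K_R$ for large $R$, and we let $v\le u$ be the solution issued from it. Proposition~\ref{PropCouple} applies with $\mathfrak m$ equal to a multiple of $\int e^{-|x|}\mu'(dx)$. Let $N\to\infty$ in~\eqref{Harnack}, and approximate the indicator of a Borel set $E$ by cylinder functions in $L^1(\mathbf P^\lambda_{t,\mu}+\mathbf Q)$. We obtain
$$\mathbf P^\lambda_{t,\mu}[E]\,\le\,\mathbf Q[E]+\big(e^{\delta^{-25}\mathfrak m^2}-1\big)^{\frac12}\,\mathbf Q[E]^{\frac12}+\delta\,,$$
together with the same inequality for the two laws interchanged. As $\delta$ is arbitrarily small, these laws have the same null sets. Exchanging the roles of $u$ and $y$ shows that $\mathbf P^\lambda_{t',\mu'}$ is also equivalent to $\mathbf Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmFeller}]
Part (i): We may assume that $B\subset B_R$ and that $d:=\|\mu-\mu'\|$ is small and positive. Take $\tau:=t$, and let $v,v'$ be issued from $\mu,\mu'$ at time $0$. Let $y$ and $y'$ be the solutions that equal $(v'_{m_*}-v_{m_*})^+$ and $(v_{m_*}-v'_{m_*})^+$ at time $m_*=n_{t/2}$. Then $v+y=v'+y'$.

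By Proposition~\ref{PropSmooth}, we can apply~\eqref{Additive} to each of the pairs $(v,v+y)$ and $(v',v'+y')$ with $\mathfrak m=Cd\log^{10}\frac1d$. Since $\frac2{27}>\frac1{14}$, this gives $|\E F(Z_t\mu)-\E F(Z_t\mu')|\preceq d^{1/14}$ uniformly over cylinder functions $F$. The bound extends to indicator functions by approximation.\vspace{.2cm}

\noindent Part (ii): Choose a cutoff $\chi_0\in C_c^\infty(\R^2)$ with values in $[0,1]$ and $\chi_0\mu\ne0$. There is an $R$ such that $B\subset B_R$ and such that $\chi_0\mu$ and $\chi_0\mu_k$ lie in $\mathcal K_R$ for all large $k$. Let $\chi\ge\chi_0$ be another smooth cutoff that equals one on $B_{r+1}$.

Apply~\eqref{Additive} with $v$, $u$, and $y$ issued from $\chi_0\mu_k$, $\chi\mu_k$, and $(1-\chi)\mu_k$. We find that
$$d_{\mathrm{TV}}\big(\mathbf P^\lambda_{t,\mu_k},\mathbf P^\lambda_{t,\chi\mu_k}\big)\,\preceq\,\bigg(\int_{|x|>r}e^{-|x|}\,\mu_k(dx)\bigg)^{2/27}\,,$$
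with a constant independent of $k$ and $r$. The same bound holds for $\mu$. For fixed $r$, part (i) gives $d_{\mathrm{TV}}(\mathbf P^\lambda_{t,\chi\mu_k},\mathbf P^\lambda_{t,\chi\mu})\to0$. We let $k\to\infty$ and then $r\to\infty$.
\end{proof}

\section{Recovering the coupling parameter from a sample}\label{SecBoundary}

We now work with the continuum flow, using three further known results.

\begin{enumerate}[(A)]
\setcounter{enumi}{3}
\item \emph{The flow property}~\cite{CM2,Tsai}. For $0<s<t$, the measures $Z_{0,s}$ and $Z_{s,t}$ are independent, and $\iint Z_{0,s}(dx,da)\,g_\varepsilon(a-b)\,Z_{s,t}(db,dy)$ converges vaguely in probability to $Z_{0,t}(dx,dy)$ as $\varepsilon\searrow0$.

\item \emph{Moments of small discs}~\cite{LZ}. With flat initial data, the fourth moment of the average of $Z_1(dx)$ over a disc of radius $\varepsilon$ is at most $(\log\frac1\varepsilon)^{6+o(1)}$.

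\item \emph{The operator domain}~\cite[Ch.~I.5]{AGHH}. The domain of $\Delta^\lambda$ consists of the functions $\psi=c\,K_0(\sqrt{2\lambda}\,|\cdot|)+\psi_0$, where $\psi_0\in H^2(\R^2)$ and $\psi_0(0)=0$. The Bessel function here is the eigenfunction of $\Delta^\lambda$, and $\Delta^\lambda\psi_0=\Delta\psi_0$. By the open mapping theorem, the graph norm is equivalent to $|c|+\|\psi_0\|_{H^2}$.
\end{enumerate}

Fix a nonnegative, nonzero $\phi\in C_c(\R^2)$. For small $\rho>0$, put
$$\delta:=\rho^{1/8}\,,\qquad\mathbf Z:=Z_1\phi\,,\qquad\mathbf Z^\circ:=Z_{1-\delta}\phi\,.$$
By~\eqref{Defh} and~\eqref{Moments}, the total mass of $\mathbf Z$ is square-integrable, $\mathbf Z^\circ\in\mathcal M_0$ almost surely, and
\begin{align}\label{TwoPoint}
\E\big[\mathbf Z^\circ(dx)\,\mathbf Z^\circ(dx')\big]\,\preceq\,\Big(1+\log^+\frac1{|x-x'|}\Big)\,dx\,dx'\,.
\end{align}
By (D) and Proposition~\ref{PropData}, the conditional law of $\mathbf Z$ given $\mathbf Z^\circ$ is that of the flow run for time $\delta$ from $\mathbf Z^\circ$. We write $\E^\circ$ and $\Cov^\circ$ for the conditional expectation and covariance.

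\subsection{The conditional mean and the fluctuation around it}

\begin{lemma}\label{LemMean}
Let $A_\rho:=\dfrac{\mathcal C_\rho(\mathbf Z)}{a(\rho)}-\dfrac{\mathcal C_{\rho/2}(\mathbf Z)}{a(\rho/2)}$. Then $\E\big|\E^\circ[A_\rho]\big|\preceq\rho^{1/8}$ for small $\rho$.
\end{lemma}

\begin{proof}
Put $k_\rho:=g_\rho/a(\rho)-g_{\rho/2}/a(\rho/2)$. Since $K_0(\sqrt{2\lambda}|x|)=\pi\int_0^\infty e^{-\lambda s}g_s(x)\,ds$, we have
$$\int g_\rho(x)\,K_0\big(\sqrt{2\lambda}|x|\big)\,dx\,=\,\frac12\int_0^\infty\frac{e^{-\lambda s}}{\rho+s}\,ds\,=\,\frac12a(\rho)+O\Big(\rho\log\frac1\rho\Big)\,.$$
Thus $k_\rho$ annihilates the Bessel function in (F) up to an error $O(\rho)$. The Sobolev embedding gives $|\psi_0(x)|\preceq|x|^{1/2}\|\psi_0\|_{H^2}$. Hence, for every $\psi$ in the domain,
$$\Big|\int k_\rho\,\psi\Big|\,\preceq\,\rho^{1/4}\big(\|\psi\|_{L^2}+\|\Delta^\lambda\psi\|_{L^2}\big)\,.$$
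The spectral theorem gives $\|T_\delta\|+\|\Delta^\lambda T_\delta\|\preceq\delta^{-1}$. By duality,
\begin{align}\label{Tk}
\|T_\delta k_\rho\|_{L^2}\,\preceq\,\rho^{1/4}\delta^{-1}\,=\,\rho^{1/8}\,.
\end{align}

Define $\|f\|_*:=\int|f(x)|(1+\log^+\frac1{|x|})\,dx$, so that $\|f\|_*\preceq\|f\|_{L^2}+\int_{|x|>1}|f|$. For $\rho'\in\{\rho,\rho/2\}$, formula~\eqref{Defh} gives $\int_{|x|>1}T_\delta g_{\rho'}\preceq\rho^{-1}e^{-1/4\delta}$. It follows that $\|T_\delta k_\rho\|_*\preceq\rho^{1/8}$ and $\|T_\delta g_{\rho/2}\|_*\preceq\rho^{-1/2}$.

By~\eqref{Moments} and~\eqref{DefC},
$$\E^\circ\big[\mathcal C_{\rho'}(\mathbf Z)\big]\,=\,\iint\big(g_{(\delta+\rho')/4}*\varphi\big)\Big(\frac{x+x'}2\Big)\,(T_\delta g_{\rho'})(x-x')\,\mathbf Z^\circ(dx)\,\mathbf Z^\circ(dx')\,.$$
The two functions $g_{(\delta+\rho')/4}*\varphi$ differ by $O(\rho)$ in $L^1$, because $\varphi$ is smooth. Using~\eqref{TwoPoint}, we conclude that
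$$\E\big|\E^\circ[A_\rho]\big|\,\preceq\,\|T_\delta k_\rho\|_*+\rho\,\|T_\delta g_{\rho/2}\|_*\,\preceq\,\rho^{1/8}\,.\qedhere$$
\end{proof}

\begin{lemma}\label{LemFluct}
For small $\rho$ and $\rho'\in\{\rho,\rho/2\}$, we have $\E\big|\mathcal C_{\rho'}(\mathbf Z)-\E^\circ[\mathcal C_{\rho'}(\mathbf Z)]\big|\preceq\rho^{1/30}$.
\end{lemma}

\begin{proof}
Put $X(y):=(g_{\rho'/2}*\mathbf Z)(y)$. The measure $\mathbf Z$ is dominated by a multiple of the flow with flat data. Covering the plane by discs of radius $\sqrt\rho$, and using (E) with Minkowski's inequality, we get $\E[X(y)^4]\preceq\rho^{-1/100}$.

Let $H(x):=(x\wedge\rho^{-1})^2$ for $x\geq0$. Then $0\le\E[X(y)^2-H(X(y))]\le\rho^2\,\E[X(y)^4]\preceq\rho$. It therefore suffices to show that
\begin{align}\label{CovInt}
\iint\varphi(y)\,\varphi(y')\,\E\Big[\Cov^\circ\big(H(X(y)),H(X(y'))\big)\Big]\,dy\,dy'\,\preceq\,\rho^{1/15}\,.
\end{align}
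By the fourth moment bound, the pairs with $|y-y'|\le\delta^{1/3}$ contribute $O(\delta^{2/3}\rho^{-1/100})$. This is $O(\rho^{1/15})$, since $\frac1{12}-\frac1{100}>\frac1{15}$.

For the other pairs we use a covariance comparison of Newman's type~\cite{Newman}. Given $\mathbf Z^\circ$, increasing Lipschitz functions of $X(y)$ and $X(y')$ are nonnegatively correlated. Indeed, for bounded functions this holds on the lattice by Harris' inequality and passes to the limit by Proposition~\ref{PropConv}, and the general case follows by truncation. Both $H(x)$ and $2\rho^{-1}x-H(x)$ are increasing and Lipschitz. Therefore
$$\Cov^\circ\big(H(X(y)),H(X(y'))\big)\,\le\,4\rho^{-2}\,\Cov^\circ\big(X(y),X(y')\big)\,.$$
By~\eqref{Defh} and~\eqref{Moments}, the covariance on the right equals
$$2\pi\iint g_{(\delta+\rho')/4}\Big(\frac{y+y'-x-x'}2\Big)\int_{0<r<s<\delta}g_r(x-x')\,G(s-r)\,g_{\delta-s+\rho'}(y-y')\,ds\,dr\,\mathbf Z^\circ(dx)\,\mathbf Z^\circ(dx')\,.$$
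By~\eqref{TwoPoint}, its expectation is at most a multiple of $\sup_{r\le2\delta}g_r(y-y')$. When $|y-y'|>\delta^{1/3}$, this is at most $\delta^{-1}e^{-\delta^{-1/3}/4}$, which is smaller than any power of $\rho$. This proves~\eqref{CovInt}.
\end{proof}

\subsection{Proofs of Theorem~\ref{ThmBoundary} and (ii) of Theorem~\ref{ThmDichotomy}}

\begin{proof}[Proof of Theorem~\ref{ThmBoundary}]
The measures $\mathbf z$ satisfying~\eqref{SampleBC} with some $\mathcal Q\in(0,\infty)$ form a Borel set. By (i) of Theorem~\ref{ThmDichotomy}, it suffices to treat $\mathbf z=1_B\mathbf Z$. Since $\varphi$ is supported inside $B$ and $\mathbf Z$ has finite mass, $\mathcal C_\rho(\mathbf Z)-\mathcal C_\rho(1_B\mathbf Z)\to0$. We may thus work with $\mathbf Z$.

Lemmas~\ref{LemMean} \&~\ref{LemFluct} give $\E|A_\rho|\preceq\rho^{1/30}$. Hence, almost surely, $A_\rho=O(\rho^{1/40})$ along $\rho=2^{-k}$. By telescoping, $\mathcal C_\rho(\mathbf Z)/a(\rho)=\mathcal Q+O(\rho^{1/40})$ for some finite $\mathcal Q\ge0$. This implies~\eqref{SampleBC}.

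If $\mathcal Q$ were zero, then $\mathcal C_\rho(\mathbf Z)$ would tend to zero. However, the Cauchy--Schwarz inequality gives $\liminf_{\rho\to0}\mathcal C_\rho(\mathbf Z)\ge\mathbf Z(\varphi)^2/\int\varphi$, which is almost surely positive. Thus $\mathcal Q>0$.
\end{proof}

\begin{proof}[Proof of (ii) of Theorem~\ref{ThmDichotomy}]
By Theorem~\ref{ThmBoundary}, for $\mathbf P^\lambda_{t,\mu}$ almost every $\mathbf z$ we have
$$\mathcal Q(\mathbf z)\,=\,\lim_{k\to\infty}\frac{\mathcal C_{2^{-k}}(\mathbf z)}{k\log2}\,>\,0\qquad\text{and}\qquad\log\lambda+\gamma\,=\,\lim_{k\to\infty}\bigg(k\log2-\frac{\mathcal C_{2^{-k}}(\mathbf z)}{\mathcal Q(\mathbf z)}\bigg)\,.$$
Thus one Borel function of $\mathbf z$, which does not depend on $t$, $\mu$, or $\lambda$, almost surely equals $\lambda$. Its level sets separate the two laws.
\end{proof}

\section{Proofs of the technical lemmas}\label{SecLemmas}

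\subsection{Proof of Lemma~\ref{LemMom}}\label{SubsecLemMom}

\begin{proof}
Part (i): Put $\alpha:=\mu-\mu'$. The $n$th term of $\|\alpha\|_N^2$ is $\sum_{z,z'}\alpha_N(z)\alpha_N(z')q_{2n}(z-z')$. By the local limit theorem, the sum of the terms with $n\ge\varepsilon N$ converges to
$$2\int_\varepsilon^1\|g_{s/2}*\alpha\|_{L^2}^2\,ds\,\le\,4\|\alpha\|^2\,.$$
By the Gaussian bound, the $n$th term is at most $\frac CN\|g_{Cn/N}*(\mu+\mu')\|_{L^2}^2$, which is decreasing in $n$. The remaining terms therefore contribute at most a multiple of $\int_0^{C\varepsilon}\|g_s*(\mu+\mu')\|_{L^2}^2\,ds$. This vanishes as $\varepsilon\searrow0$.\vspace{.2cm}

\noindent Part (ii): We first show that $\sup_xU_k(x)\preceq\bar U_k/k$. In diagonal coordinates, the normalization of $q_i^2$ is the product of two copies of the hypergeometric law $\binom ij^2/\binom{2i}i$. The generating polynomial of this law has only real zeros. Hence it is the law of a sum of independent Bernoulli variables, and its variance is $\frac{i^2}{4(2i-1)}\ge\frac i8$. Each normalized convolution in the definition of $U_k$ thus has two independent coordinates that are Bernoulli sums with variance at least $\frac k8$. The atoms of such a sum are $O(k^{-1/2})$, which proves the claim.

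Next we show that
\begin{align}\label{Pair}
\E\big[v_n(z)\,v_n(z')\big]\,\preceq\,N^{-2}\big(1+\mathcal G(z-z')\big)\,.
\end{align}
For $\mu\in\mathcal K_R$, both $\mu(\R^2)$ and $\|\mu\|_N$ are $O(1)$. In particular, $\bar v_n\preceq N^{-1}$. In~\eqref{CovPoint} with $u=v$, one of the numbers $a$, $b-a$, $n-b$ is at least $n/3$. We treat the three cases in turn.
\begin{itemize}
\item If $a\ge n/3$, then $\bar v_a(x)^2\preceq N^{-2}$. The sum over $a,x$ of $\sigma^2U_{b-a}(y-x)$ is $O(1)$ by~\eqref{Renewal}, and the remaining sum over $b,y$ is at most $\mathcal G(z-z')$.
\item If $b-a\ge n/3$, then $\sigma^2U_{b-a}(y-x)\preceq N^{-2}$ by (A) and the claim above. The remaining sums are at most $\|\mu\|_N^2\,\mathcal G(z-z')$.
\item If $n-b\ge n/3$, then the product of the two factors $q_{n-b}$ is $O(N^{-2})$. The remaining sums are $O(\|\mu\|_N^2)$ by~\eqref{Renewal}.
\end{itemize}
This proves~\eqref{Pair}.

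Summing~\eqref{Pair} with the help of~\eqref{Green} gives the bound on $\mathcal E$, and it also gives $\E[v_n(Q)^2]\preceq\delta^4\log\frac1\delta$. The local limit theorem gives $\E[v_n(Q)]\succeq\delta^2$. Finally, $v_n(Q)$ is a finite positive combination of exponentials of linear functions of $\omega$, so its logarithm is convex and Lipschitz. By~\eqref{NegMom}, $\E[v_n(Q)^{-1}]\preceq\delta^{-2}\log\frac1\delta\le\delta^{-3}$.
\end{proof}

\subsection{Proof of Lemma~\ref{LemGir}}\label{SubsecLemGir}

\begin{proof}
Let $\mathcal D:=\exp(-\sum\eta\omega-\frac12\sum\eta^2)$ and $\mathbb Q:=\mathcal D\,\Prob$. Since $\eta(n,\cdot)$ is $\F_n$-measurable, conditioning successively in time shows that $\mathbb Q$ is a probability measure under which $\omega+\eta$ is a family of independent standard Gaussians. Moreover,
$$\E_{\mathbb Q}\big[\mathcal D^{-2}\big]\,=\,\E\Big[e^{\sum\eta\omega-\frac12\sum\eta^2}\,e^{\sum\eta^2}\Big]\,\le\,e^A\,.$$
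We write $\E[H(\omega+\eta)]=\E[H(\omega)]+\E_{\mathbb Q}[(\mathcal D^{-1}-1)H(\omega+\eta)]$. The result follows from the Cauchy--Schwarz inequality and $H^2\le H$.
\end{proof}

\subsection{Proof of Lemma~\ref{LemQV}}\label{SubsecLemQV}

\begin{proof}
Put $\alpha_n:=(1-\kappa_n)w_n\chi_n$ and $\widetilde Y_n:=\sum_z\alpha_n(z)\le Y_n$. Since $P\chi_{n+1}=\chi_n$, we have $Y_{n+1}=\langle e_n,\alpha_n\rangle$. Hence $Y$ is a supermartingale.

When $\widetilde Y_n>0$, write $Y_{n+1}=\widetilde Y_n(1+x)$. Given $\F_n$, the variable $x$ is a convex combination of the independent centered variables $e_n(z)-1$, whose fourth moments are $O(\sigma^4)$. Thus
$$\E[x^2|\F_n]\,=\,\sigma^2\,\langle\alpha_n,\alpha_n\rangle\,\widetilde Y_n^{-2}\qquad\text{and}\qquad\E[x^4|\F_n]\,\le\, C\sigma^2\,\E[x^2|\F_n]\,\le\,\tfrac12\,\E[x^2|\F_n]\,.$$
For $x\ge-1$ we have $\sqrt{1+x}\le1+\frac x2-\frac1{12}(x^2-x^4)$. With the convention $0/0=0$, it follows that
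$$\E\big[Y_{n+1}^{1/2}\,\big|\,\F_n\big]\,\le\,Y_n^{1/2}-\frac1{24}\,\sigma^2\,\langle\alpha_n,\alpha_n\rangle\,Y_n^{-3/2}\,.$$
Therefore $\Sigma:=\sigma^2\sum_{m\le n<n_t}\langle\alpha_n,\alpha_n\rangle Y_n^{-3/2}$ has conditional mean at most $24Y_m^{1/2}$.

On the event in the lemma, either $\max_{n\ge m}Y_n^{1/2}>r^{1/2}$ or $\Sigma>r^{1/2}$. By the maximal inequality for the supermartingale $Y^{1/2}$, the first alternative has conditional probability at most $(Y_m/r)^{1/2}$. By Markov's inequality, the second has conditional probability at most $24(Y_m/r)^{1/2}$.
\end{proof}

\begin{appendix}

\section{Measure-valued initial data}\label{AppData}

\begin{proof}[Proofs of Propositions~\ref{PropData} \&~\ref{PropConv}]
By translation invariance, the estimates need only be checked for $s=0$. Let $\phi$ be a bounded integrable signed density, and let $\psi$ be bounded and square-integrable. The identity $g_{r/2}(a-x)g_{r/2}(a-x')=g_r(x-x')g_{r/4}(a-\frac{x+x'}2)$ turns~\eqref{Moments} into
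\begin{align}\label{VarForm}
\Var\big((Z_t\phi)(\psi)\big)=2\pi\int_{0<r<s<t}\iint(g_{r/2}*\phi)(a)^2\,G(s-r)\,g_{(s-r)/4}(b-a)\,(g_{(t-s)/2}*\psi)(b)^2\,da\,db\,ds\,dr\,.
\end{align}
Together with the formula for the mean, this gives $\E[(Z_t\phi)(\psi)^2]\le C_{t,\psi}\|\phi\|^2$.

For $\mu\in\mathcal M_0$ we have $\|g_\varepsilon*\mu-\mu\|\to0$. Hence $Z_t(g_\varepsilon*\mu)(\psi)$ converges in $L^2$ for each such $\psi$, and the positive measures $Z_t(g_\varepsilon*\mu)$ converge vaguely in probability. Linearity, the mean formula, and~\eqref{VarForm} pass to the limit, and polarization gives the covariance. For admissible $\mu$ and a bounded set $D$, the mean formula gives $\E[(Z_t\mu)(D)]\le C_{t,D}\int e^{-|x|}\mu(dx)$. This proves Proposition~\ref{PropData}.

On the lattice, let $v$ and $v'$ be issued from $\mu,\mu'\in\mathcal M_0$, and let $\psi\in C_c(\R^2)$. The means of $v_{n_t}(\psi)$ and $v'_{n_t}(\psi)$ converge by the central limit theorem. By~\eqref{CovPoint}, \eqref{Renewal}, and (i) of Lemma~\ref{LemMom},
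$$\limsup_{N\to\infty}\,\E\Big[\big(v_{n_t}(\psi)-v'_{n_t}(\psi)\big)^2\Big]\,\le\,C_{t,\psi}\,\|\mu-\mu'\|^2\,.$$
Nonnegative densities in $C_c(\R^2)$ are dense in $\mathcal M_0$ for $\|\cdot\|$. The joint convergence in~\cite[Thm.~1.1]{CSZ} therefore extends to $\mathcal M_0$. For admissible $\mu$, the initial mass outside $B_R$ contributes at most $C_{t,\psi}\int_{|x|\ge R}e^{-|x|}\mu(dx)$ in $L^1$, uniformly in $N$. Letting $R\to\infty$ proves Proposition~\ref{PropConv}.
\end{proof}

\end{appendix}

\end{document}
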